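# Averages over primes in progressions near $L^1$: an $L\log\log^* L$ theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximal function along the primes in an arithmetic progression satisfies a weak-type $L\log\log^*L$ inequality, where $\log^*$ is the inverse of the tower function. The inequality is unconditional, effective, and uniform in the modulus $y$ for averages of length $N\ge y^{1+\epsilon}$. It is optimal up to a factor $\log\log\log^*L$. We also prove the $\ell^r$-improving inequality in the same range, with the sharp dependence on $r$.

## 1. Introduction

For $y\ge1$ and $(b,y)=1$, let
$$A_{N,y,b}f(x)=\frac{\phi(y)}N\sum_{\substack{n<N\\ n\equiv b\ (\mathrm{mod}\ y)}}\Lambda(n)f(x-n).$$
Write $A_N=A_{N,1,1}$ and $r'=r/(r-1)$.

### Previous results

Giannitsi, Lacey, Mousavi and Rahimi [3] proved, for $1<r<2$ and $\delta>0$, that
$$\|A_{N,y,b}f\|_{r'}\le C_r(y/N)^{1/r-1/r'}\|f\|_r\qquad\text{if } N>N_{r,y}=\exp(C_{r,\delta}y^\delta).$$
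They also proved an $\ell^r$ maximal inequality over $N>N_{r,y}$ for every $r>1$, uniformly in the progression. Their bounds are ineffective.

More is known when $y=1$.

- The maximal and pointwise ergodic theorems for $r>1$ are due to Bourgain [1] and Wierdl [15]. The improving inequality is due to Han, Krause, Lacey and Yang [5].
- Trojan [13] proved $\#\{\sup_NA_N1_F>\lambda\}\ll\lambda^{-1}\log^2(e/\lambda)|F|$ for $0<\lambda<1$, and pointwise convergence in $L(\log L)^2\log\log L$.
- Assuming GRH, Lacey, Mousavi and Rahimi [6] replaced $\log^2$ by $\log$ in these maximal estimates. For $F,G\subset[0,N]$ of densities $\alpha,\beta$, they proved $N^{-1}\langle A_N1_F,1_G\rangle\ll\alpha\beta\log^t(e/\alpha\beta)$ with $t=2$, and with $t=1$ under GRH. For $\alpha\beta\gg(\log N)^{-2}$, Mallesham [9] had obtained a double logarithm.
- LaVictoire [7], building on Buczolich and Mauldin [2], showed that the weak $(1,1)$ inequality fails. His theorem gives no rate.

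To my knowledge, [13] and [6] contain the best endpoint maximal bounds to date. They are the ones quoted in the recent papers [8, 10].

### New results

Let $\exp_k$ be the $k$-fold iterate of $\exp$, and put
$$\log^*t=\min\{k\ge0:\exp_k(1)\ge t\},\qquad \kappa(t)=\log(3+\log^*t),$$
$$\rho(N,y)=\frac{\log N}{\log(N/y)},\qquad A^*_{y,b}f=\sup_{N\ge2y}\frac{|A_{N,y,b}f|}{\rho(N,y)}.$$
The factor $\rho$ is the one in the Brun–Titchmarsh inequality. It equals $1$ when $y=1$, and it is at most $1+1/\epsilon$ when $N\ge y^{1+\epsilon}$. It cannot be omitted: take $N=2y$, $f=1_{\{0\}}$, and primes $b,y$ with $y/2<b<y$.

**Theorem 1.** There is an effective absolute constant $C$ such that, for all coprime $b,y$ and all $\lambda>0$,
$$\#\{x:A^*_{y,b}f(x)>\lambda\}\le C\sum_x\frac{|f(x)|}\lambda\,\kappa\Big(\frac{|f(x)|}\lambda\Big).\tag{1}$$
Moreover, $\|A^*_{y,b}f\|_r\le C\,(r'\kappa(r'))^{1/r}\|f\|_r$ for $1<r<\infty$.

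**Theorem 2.** There is an effective absolute constant $C$ such that, for all coprime $b,y$, all $N\ge2y$ and all $1<r\le2$,
$$\|A_{N,y,b}f\|_{r'}\le C\,r'\rho(N,y)\,(y/N)^{1/r-1/r'}\|f\|_r.$$
The order of growth $r'$ is best possible.

Taking $r'=2+\log(1/\alpha\beta)$ gives the case $t=1$ of the fixed-scale bound of [6] without GRH.

**Theorem 3.** Fix coprime $b,y$ and a number $N_0$. For all sufficiently large $X$ there is a periodic $f:\mathbb Z\to[0,X]$, of mean $O(\log\kappa(X)/\kappa(X))$, such that
$$\max_{N_0\le N\le X}A_{N,y,b}f(x)\ge\tfrac12\qquad\text{for every }x\in\mathbb Z.$$
This remains true if proper prime powers are omitted from the averages.

**Corollary 4.**

(a) For large $X$, the weak $(1,1)$ norm of $\max_{2\le N\le X}|A_Nf|$ lies between $c\,\kappa(X)/\log\kappa(X)$ and $C\kappa(X)$.

(b) Let $\tau$ preserve a probability measure, and suppose $\int|f|\kappa(|f|)<\infty$. Then $\pi(N)^{-1}\sum_{p\le N}f(\tau^px)$ converges almost everywhere.

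(c) Let $\psi\ge1$ be nondecreasing, with $\psi=o(\kappa/\log\kappa)$. Then there are an ergodic system and an $f\ge0$ with $\int f\psi(f)<\infty$ for which these averages diverge almost everywhere.

Thus both theorems of [3] extend from $N>\exp(Cy^\delta)$ to $N\ge y^{1+\epsilon}$. Even for $y=1$, Theorem 1 is stronger than what was known under GRH. The gap of a factor $\log\kappa$ between Theorems 1 and 3 is not closed here.

### Method and credits

We first replace the primes by the integers without small prime factors, where "small" depends on the size of $f$. This leads to a maximal function $\sup_{Q\ni x}S_Q(x)$ over dyadic intervals $Q$. Here $S_Q(\omega)$ is periodic in $\omega$, and is a martingale in $Q$ for each fixed $\omega$. The main new point is that $\omega$ can be treated as independent of $x$ as long as the values of $f$ stay within one level of an exponential tower. Summing over the levels costs the logarithm of their number.

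The smooth Selberg weights are handled as in Green and Tao [4]. Combining a sieve majorant with the large sieve follows Ramaré and Ruzsa [11] and Mallesham [9]. Step 1 of Section 4 uses the Fefferman–Christ $L^2$ method, in the discrete form of Urban and Zienkiewicz [14]. Step 4 is the summation argument of Stein and Weiss [12], and Lemma 8 uses Maurey's sampling method. The lower bound borrows thickened residue sets, periodic rearrangement and the gluing of two earlier stages from [2, 7], and uses them in a different, more efficient recursion.

## 2. Sieve preliminaries

Implied constants are absolute, and intervals are intervals of integers. The average of $F$ over $J$ is $\langle F\rangle_J$. The mean of a periodic function, usually of the variable $\omega$, is $\mathbb EF$. The density of a periodic set is $\mathbb P(E)$. Functions with coprime periods are independent. We often use:
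$$\langle F\rangle_J\le2\,\mathbb EF\quad\text{if }F\ge0\text{ has a period at most }|J|.\tag{2}$$

Assume $1\le b\le y$. For squarefree $d$ coprime to $y$, let $I_d(m)=1_{d\mid ym+b}$, the indicator of one residue class modulo $d$. Put
$$B(z)=\prod_{p\le z,\ p\nmid y}\Big(1-\frac1p\Big)^{-1},\qquad \nu_z=B(z)\prod_{p\le z,\ p\nmid y}(1-I_p).$$
Then $\mathbb E\nu_z=1$. For $2\le z\le z'$, Mertens' estimates give
$$\frac{\phi(y)}y\log z\ll B(z)\ll\log z,\qquad \frac{B(z')}{B(z)}\ll\frac{\log z'}{\log z},\qquad \nu_{z'}\ll\frac{\log z'}{\log z}\,\nu_z.\tag{3}$$

### Reduction to sifted sets

Fix a large absolute integer $n_0$. For $n\ge n_0$ put
$$R_n=2^{n/10},\qquad w_n=2^{-n}\nu_{R_n}1_{[0,2^{n-2})}.$$
Let $e_n(m)=n2^{-n}\Lambda(ym+b)/\log(y2^n)$ if $0\le m<2^n$ and $ym+b$ is a power of a prime $p\le R_n$. Let $e_n(m)=0$ otherwise. The powers of one prime up to $y2^n$ have total $\Lambda$-weight at most $\log(y2^n)$, so
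$$\|e_n\|_\infty\le n2^{-n},\qquad\|e_n\|_1\le n2^{-n}R_n.\tag{4}$$

Given $N\ge2y$, put $M=N/y$ and $n=n_0+\lceil\log_2M\rceil$. For $m\geq 0$ with $ym+b<N$, (3) gives
$$\frac1{\rho(N,y)}\frac{\phi(y)}N\Lambda(ym+b)=\frac{\log M}M\,\frac{\phi(y)}y\,\frac{\Lambda(ym+b)}{\log N}\ll w_n(m)+e_n(m).$$
For $f\ge0$ and $0\le c<y$, write $f_c(u)=f(yu+c)$. Then
$$\rho(N,y)^{-1}A_{N,y,b}f(yx+b+c)\ll(w_n+e_n)*f_c(x).\tag{5}$$
By summing over $c$, Theorems 1 and 2 reduce to the corresponding bounds for the kernels $w_n+e_n$, with $2^n$ in place of $N/y$.

### Four lemmas

**Lemma 5 (Brun's pure sieve).** Let $z\ge2$ and $k\ge1$. Let $\mathcal S$ be obtained from $\mathbb Z$ by removing at most $k$ residue classes modulo each prime $p\le z$. Let $\mathcal C$ be a residue class modulo $d$, where $d$ has no prime factor $\le z$. For every interval $J$ and every integer $s\ge10k\log z$,
$$\big|\langle1_{\mathcal S\cap\mathcal C}\rangle_J-\mathbb P(\mathcal S\cap\mathcal C)\big|\le\frac{2e^{-s}}d+\frac{(kz)^s}{|J|}.$$

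*Proof.* Let $E_p$ be the set removed at $p$. For a set $U$ of primes $\le z$, let $E_U=\bigcap_{p\in U}E_p$. The Bonferroni inequalities give
$$\Big|1_{\mathcal S}-\sum_{|U|<s}(-1)^{|U|}1_{E_U}\Big|\le\sum_{|U|=s}1_{E_U}.$$
Since $\sum_{p\le z}1/p\le\log z$, the right side has mean at most $(k\log z)^s/s!\le e^{-s}$.

The set $E_U\cap\mathcal C$ is a union of at most $k^{|U|}$ residue classes. Its frequency in $J$ therefore differs from its density $\mathbb P(E_U)/d$ by at most $k^{|U|}/|J|$. There are at most $z^s$ sets $U$ with $|U|\le s$, and the lemma follows. ∎

Fix a smooth $\chi:\mathbb R\to[0,1]$ supported in $[-1,1]$, with $\chi(0)=1$. For $6\le z\le R$ put
$$\theta=\sum_d\mu(d)\chi\Big(\frac{\log d}{\log R}\Big)I_d,\qquad V=\frac{B(z)}{B(R)}.$$
Here $d$ runs over the squarefree products of primes $p\in(z,R]$ with $p\nmid y$, including $d=1$. Since $\theta=1$ on the support of $\nu_R$,
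$$\nu_R\le\nu_z\theta^2/V.\tag{6}$$
Also, $\theta^2$ is a linear combination of the $I_d$ with $d\le R^2$. The coefficient of $I_d$ has modulus at most $\prod_{p\mid d}3$, and the moduli of all the coefficients sum to at most $R^2$.

**Lemma 6.** We have $\mathbb E\theta^2\ll V$ and $\mathbb E\theta^4\ll V$. Every Fourier coefficient of the periodic function $\theta^2$ at a nonzero frequency is $O(V/z)$.

*Proof.* Write $\chi(s)=\int\widehat\chi(t)e^{ist}\,dt$, with $\widehat\chi$ rapidly decreasing. For $k\in\{2,4\}$,
$$\theta^k=\int_{\mathbb R^k}\prod_p\big(1+(\gamma_p-1)I_p\big)\prod_{j=1}^k\widehat\chi(t_j)\,dt,\qquad\gamma_p=\prod_{j=1}^k\big(1-p^{it_j/\log R}\big).$$
With $\sigma=2+|t_1|$, we have $|\gamma_p|\le16\min(1,\sigma\log p/\log R)$. Splitting at $p=R^{1/\sigma}$ and using Mertens' estimates gives $\sum_p|\gamma_p|/p\le16\log\sigma+O(1)$.

The mean of the factor at $p$ has modulus at most $m_p=(1-1/p)(1+2|\gamma_p|/p)$. Hence $\prod_pm_p\ll V\sigma^{32}$, and integration proves the moment bounds.

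For $k=2$, each other Fourier coefficient of the factor at $p$ has modulus at most $5/p\le(6/z)m_p$. Fourier coefficients multiply over distinct primes, so the last assertion follows in the same way. ∎

Take $z=6$ and $R=R_n$. If $|J|=2^n$, then $\langle\theta^2\rangle_J\le\mathbb E\theta^2+R^22^{-n}\ll V$, since $V\gg1/n$. By (6),
$$\langle\nu_{R_n}\rangle_J\ll1\qquad(|J|=2^n).\tag{7}$$

**Lemma 7.** For $n\ge n_0$ there is a real function $D_n$ such that $\nu_{R_n}\le C\nu_{n^{20}}+D_n$ and, for every interval $Q$ of length $2^n$ and all $u,v\in Q$,
$$\Big|\frac1{|Q|}\sum_{x\in Q}D_n(x-u)D_n(x-v)\Big|\ll n^{-2}+B(R_n)1_{u=v}.$$

*Proof.* Take $R=R_n$ and $z=n^{20}$. Put $\eta=\theta^2-\mathbb E\theta^2=\sum_dc_dI_d$ and $D_n=\nu_z\eta/V$. The majorization follows from (6) and Lemma 6. We have
$$\sum_d|c_d|\ll R^2,\qquad\sum_{d,e}\frac{|c_dc_e|}{[d,e]}\ll\prod_{p\le R}\Big(1+\frac{15}p\Big)\ll n^{15}.$$

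The product $I_d(x-u)I_e(x-v)$ is the indicator of a class modulo $[d,e]$ if $(d,e)\mid u-v$, and is zero otherwise. Expand both copies of $\eta$ and apply Lemma 5 with $k=2$ and $s=\lceil\sqrt n\,\rceil$. Up to an error
$$\ll B(R)^2\big(n^{15}e^{-s}+R^4(2z)^s2^{-n}\big)\ll n^{-2},$$
the average in the statement equals
$$V^{-2}\,\mathbb E[\nu_z(\omega-u)\nu_z(\omega-v)]\cdot\mathbb E[\eta(\omega-u)\eta(\omega-v)].\tag{8}$$
The first expectation lies in $[0,B(z)]$. If $u=v$, Lemma 6 shows that (8) is $\ll B(z)/V=B(R)$.

Suppose $u\ne v$. Since $\mathbb E\eta=0$, the second expectation equals
$$\sum_{d,e}c_dc_e\Big(\frac{1_{(d,e)\mid u-v}}{[d,e]}-\frac1{de}\Big).$$
Terms with $(d,e)=1$ vanish. In the other terms, fix a common prime factor $p>z$ and bound the remaining sum by the Euler product above. As $u-v$ has at most $n$ prime factors, the total is
$$\ll n^{15}\Big(\sum_{p>z,\ p\mid u-v}\frac1p+\sum_{p>z}\frac1{p^2}\Big)\ll\frac{n^{16}}z=n^{-4}.$$
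Finally, $B(z)V^{-2}\le B(R)^2\ll n^2$. ∎

The next lemma substitutes for (2) on intervals much shorter than the period.

**Lemma 8.** Let $L$ be a sufficiently large integer, and suppose $2\le z\le e^L$ and $B(z)\le L$. Let $(S_j)$ be a family of at most $L$ functions, each a convex combination of $0$ and translates of functions $\nu_w$ with $w\le z$. If $|J|\ge\exp(L^8)$, then
$$\frac{\#\{x\in J:\max_jS_j(x)>3\}}{|J|}\le\mathbb P\big(\max_jS_j>1\big)+\frac3L.$$

*Proof.* For each $j$, draw $L^4$ independent samples from the convex combination defining $S_j$. Let $\widetilde S_j$ be their average. The samples take values in $[0,L]$, so $\widetilde S_j(x)$ has expectation $S_j(x)$ and variance at most $L^{-2}$.

Let $E$ be the random periodic set $\{\max_j\widetilde S_j>2\}$. By Chebyshev's inequality and a union bound, for every integer $x$,
$$1_{\max_jS_j(x)>3}-\frac1L\le\Pr(x\in E)\le1_{\max_jS_j(x)>1}+\frac1L.\tag{9}$$

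Now fix the samples. Then $1_E$ is a Boolean function of at most $k=L^5$ indicators, namely those of the supports of the nonzero samples. It is therefore a linear combination of products of these indicators, with coefficients of total modulus at most $4^k$. Lemma 5 applies to each product, with $d=1$ and $s=10L^6$. Hence
$$|\langle1_E\rangle_J-\mathbb P(E)|\le4^{L^5}\big(2e^{-10L^6}+e^{20L^7-L^8}\big)\le1/L.$$
Average over the samples and use (9). ∎

## 3. Proof of Theorem 2

Let $R=R_n$, and let $J$ be an interval of length $H=2^{n+1}$. Let $F,G\subset J$ have densities $\alpha,\beta>0$. We claim that
$$H^{-2}\sum_{u\in F,\ x\in G}\nu_R(x-u)\ll\alpha\beta\log\frac e{\alpha\beta}.\tag{10}$$
Put $z=6/(\alpha\beta)$. If $z>R$, this follows from $\nu_R\ll\log R$.

Otherwise, (6) gives $\nu_R\ll(\log z)\theta^2/V$. The frequencies of $\theta^2$ have denominators at most $R^2$. The large sieve inequality states that
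$$\sum_{q\le R^2}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\Big|\sum_{u\in F}e^{2\pi iau/q}\Big|^2\le(H+R^4)|F|,$$
and likewise for $G$. Expand $\theta^2$ in its Fourier series, and use Lemma 6 and Cauchy–Schwarz. The left side of (10) is then $\ll(\log z)(\alpha\beta+\sqrt{\alpha\beta}/z)$, which proves the claim.

Let $f\ge0$ satisfy $\langle f^r\rangle_J=1$. Let $\alpha(s)$ be the density of $\{f>s\}$ in $J$, and let $f^\downarrow$ be the decreasing rearrangement of $f$ on $(0,1)$. Hölder's inequality gives $\int_0^\infty\alpha(s)\,ds\le1$ and
$$\int_0^\infty\alpha(s)\log\frac e{\alpha(s)}\,ds=\int_0^1f^\downarrow(t)\log\frac1t\,dt\le\Gamma(r'+1)^{1/r'}\le r'.$$
Integrating (10) over the level sets of $f,g\ge0$, and using homogeneity, we obtain
$$\sum_{u,x\in J}w_n(x-u)f(u)g(x)\ll r'H^{1-2/r}\|f\|_{\ell^r(J)}\|g\|_{\ell^r(J)}.$$
Sum over $J=[j2^n,(j+2)2^n)$, using Cauchy–Schwarz and $r\le2$. By duality,
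$$\|w_n*f\|_{r'}\ll r'2^{-n(1/r-1/r')}\|f\|_r.$$
The same bound holds for $e_n$ by Young's inequality, since (4) gives
$$\|e_n\|_{r'/2}\le n2^{-n}2^{n/(5r')}\ll r'2^{-n+2n/r'}.$$
With (5), this proves the inequality.

For sharpness, take $y=1$, $f=1_{\{0\}}$ and $N=\lceil e^{r'}\rceil$. Then $\|A_Nf\|_{r'}\gg r'/N$, while $N^{-(1/r-1/r')}\ll1/N$. ∎

## 4. Proof of Theorem 1

We may assume that $f\ge0$ is finitely supported. By (4), $\sum_n\|e_n\|_1\ll1$, so only the kernels $w_n$ need attention.

Consider the standard dyadic grid, and the grid whose intervals of length $2^n$ are shifted by $\sum_{0\le2i<n}4^i$. Both grids are nested. For $n\ge1$, the shift lies between $\frac14 2^n$ and $\frac23 2^n$. Hence every interval of length $2^{n-2}$ lies in an interval of length $2^n$ from one of the two grids.

Fix either grid and call its intervals dyadic. Let $Q_n(x)$ be the dyadic interval of length $2^n$ containing $x$. Write
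$$h*_Qf(\omega)=\frac1{|Q|}\sum_{u\in Q}h(\omega-u)f(u)\qquad(\omega\in\mathbb Z).$$
By rescaling and the bound $\kappa(Ct)\ll\kappa(t)$, inequality (1) will follow once we show, for some absolute $C$, that
$$\#\Big\{x:\sup_{n\ge n_0}\nu_{R_n}*_{Q_n(x)}f(x)>C\Big\}\ll\sum_uf(u)\kappa(f(u)).\tag{11}$$

Let $\Omega_\lambda(f)$ be the union of the dyadic intervals $Q$ with $\langle f\rangle_Q>\lambda$. Then
$$|\Omega_\lambda(f)|\le\|f\|_1/\lambda.\tag{12}$$
Put $\Omega=\Omega_1(f)$. Call a set *negligible* if it has $O(\|f\|_1)$ elements.

### Step 1: removing the large sieving primes

Put $a_n=2^n/B(R_n)$. By (3), $a_{n+k}\gg2^ka_n/(k+1)$ for $k\ge0$. Therefore, for $t>0$,
$$\sum_{n:\,a_n<t}a_n\ll t,\qquad\sum_{n:\,a_n\ge t}a_n^{-1}\ll t^{-1}.\tag{13}$$

Let $f^{(n)}=f1_{f\le a_n}$. Consider the points $x$ such that $\nu_{R_n}*_{Q_n(x)}(f-f^{(n)})(x)\ne0$ for some $n$. By (7), the support of $\nu_{R_n}$ has $O(a_n)$ points in any interval of length $2^n$. So the number of such $x$ is
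$$\ll\sum_u\sum_{n:\,a_n<f(u)}a_n\ll\|f\|_1.$$

If $|Q|=2^n$ and $\langle f\rangle_Q\le1$, expanding the square and using Lemma 7 gives
$$\sum_{x\in Q}|D_n*_Qf^{(n)}(x)|^2\ll n^{-2}\sum_{u\in Q}f(u)+a_n^{-1}\sum_{u\in Q}f^{(n)}(u)^2.$$
Sum over these $Q$ and over $n$. By (13),
$$\sum_{x\notin\Omega}\sum_n|D_n*_{Q_n(x)}f^{(n)}(x)|^2\ll\|f\|_1.$$
Hence, outside a negligible set,
$$\nu_{R_n}*_{Q_n(x)}f(x)\ll1+\nu_{n^{20}}*_{Q_n(x)}f(x)\quad\text{for all }n\ge n_0.\tag{14}$$

### Step 2: matching the sieve level to the size of $f$

For $j\ge0$ let $h_j=2^{2^j}$ and $H_j=2^{h_j}$. For $j\ge1$ let
$$\sigma_j=\nu_{h_{j-1}},\qquad W_j=\prod_{p\le h_{j-1}}p.$$
The function $\sigma_j$ has period $W_j\le4^{h_{j-1}}\le H_j$. By (3),
$$\sigma_j\ll2^j,\qquad\sigma_{j+1}\ll\sigma_j,\qquad\nu_{n^{20}}\ll\sigma_j\quad\text{if }h_j\le n<h_{j+1}.$$
Put $f_i=f1_{H_i<f\le H_{i+1}}$, and fix a large absolute integer $i_0$. We claim that, outside a negligible set,
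$$\sup_n\nu_{R_n}*_{Q_n(x)}f(x)\ll1+\sup_{Q\ni x}\sum_{i\ge i_0}\sigma_i*_Qf_i(x).\tag{15}$$

By (14), it suffices to bound $\sigma_j*_Qf(x)$ when $x\in Q\setminus\Omega$ and $H_j\le|Q|<H_{j+1}$. By (2), the part where $f\le H_{i_0}$ contributes $O(1)$. Since $f\le|Q|$ on $Q$, only the $f_i$ with $i\le j$ occur. For these,
$$\sigma_j\le C\sigma_i+\sum_{i+3\le l<j}\Delta_l,\qquad\text{where }\Delta_l=\sigma_{l+1}-\sigma_l.$$
Define
$$M_{i,l}(x)=\sup_{Q\ni x,\ |Q|\ge H_{l+1}}|\Delta_l*_Qf_i(x)|.$$
We shall prove
$$\sum_{x\notin\Omega}M_{i,l}(x)^2\ll\frac{2^l}{h_{l-2}}\|f\|_1\qquad(l\ge i+3).\tag{16}$$
The series $\sum_ll\,(2^l/h_{l-2})^{1/2}$ converges. So (16) and the triangle inequality in $\ell^2$ show that $\sum_{i}\sum_{l\ge i+3}M_{i,l}\le1$ outside a negligible set. This gives (15).

*Proof of (16).* Consider all dyadic intervals of length $H_{l+1}$, together with the longer dyadic intervals on which $f$ has average greater than $1$. Let $\mathcal J$ be the set of maximal members of this family. It partitions $\mathbb Z$, and maximality gives $\langle f\rangle_J\le2$ for $J\in\mathcal J$. If $x\notin\Omega$, every $Q\ni x$ with $|Q|\ge H_{l+1}$ is a union of members of $\mathcal J$.

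Set $g(u,\omega)=\Delta_l*_Jf_i(\omega)$ for $u\in J\in\mathcal J$, and
$$g^*(x,\omega)=\sup_{Q\ni x,\ |Q|\ge H_{l+1}}|\langle g(\cdot,\omega)\rangle_Q|.$$
Then $M_{i,l}(x)=g^*(x,x)$ for $x\notin\Omega$. The function $g^*$ is constant in $x$ on dyadic intervals of length $H_{l+1}$. In $\omega$ it has period $W_{l+1}\le H_{l+1}$. By (2) and Doob's $L^2$ maximal inequality,
$$\sum_{x\notin\Omega}M_{i,l}(x)^2\le2\,\mathbb E\sum_xg^*(x,\omega)^2\le8\sum_{J\in\mathcal J}|J|\,\mathbb E|\Delta_l*_Jf_i|^2.\tag{17}$$

Let $\mathcal P$ be the set of primes in $(h_{l-1},h_l]$ that do not divide $y$. Then $\sum_{p\in\mathcal P}1/p\ll1$. Let $k(m)$ be the number of primes in $\mathcal P$ dividing $m$. We have
$$\Delta_l=\sigma_l(\xi-1),\qquad\xi=\prod_{p\in\mathcal P}\frac{1-I_p}{1-1/p}.$$
Here $\mathbb E\xi=1$, and $\xi$ and $\sigma_l$ have coprime periods. Since $1-2/p\le(1-1/p)^2$,
$$\mathbb E\,\xi(\omega-u)\xi(\omega-v)\le\prod_{p\in\mathcal P,\ p\mid u-v}\Big(1-\frac1p\Big)^{-1}\le1+C\,\frac{k(u-v)}{h_{l-1}}.$$
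Consequently,
$$\mathbb E\,\Delta_l(\omega-u)\Delta_l(\omega-v)\le C\,2^l\,k(u-v)/h_{l-1}.\tag{18}$$

As $l\ge i+3$, we have $f_i\le2^{h_{l-2}}$. Considering the cases $k\le h_{l-2}$ and $k>h_{l-2}$ separately gives
$$f_i(v)k(u-v)\le h_{l-2}f_i(v)+4^{k(u-v)}.$$
By (2), the last term has average at most $2\prod_{p\in\mathcal P}(1+3/p)\ll1$ over $v\in J$. The left side therefore has average $O(h_{l-2})$ over $v\in J$.

Expand the square and use (18), $f_i\ge0$ and $h_{l-1}=h_{l-2}^2$. This yields
$$\mathbb E|\Delta_l*_Jf_i|^2\ll2^l\langle f_i\rangle_J/h_{l-2}.$$
Inserting this in (17) proves (16).

### Step 3: weak type $(1,1)$ on one level of the tower

Define $i_{k+1}=2^{i_k-4}$ for $k\ge0$, and put
$$F_k=\sum_{i_k\le i<i_{k+1}}f_i,\qquad\mathcal M_k(x)=\sup_{Q\ni x}\sum_{i_k\le i<i_{k+1}}\sigma_i*_Qf_i(x).$$

**Proposition 9.** For $0<\lambda\le1$, we have $\#\{\mathcal M_k>4\lambda\}\ll\|F_k\|_1/\lambda$, uniformly in $k$.

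*Proof.* Write $\alpha=i_k$, $\beta=i_{k+1}$ and $F=F_k$. Put
$$G(u,\omega)=\sum_{\alpha\le i<\beta}f_i(u)\sigma_i(\omega-u),\qquad S_Q(\omega)=\langle G(\cdot,\omega)\rangle_Q.$$
Then $\mathcal M_k(x)=\sup_{Q\ni x}S_Q(x)$ and $\mathbb E\|G(\cdot,\omega)\|_1=\|F\|_1$. Applying (12) for each fixed $\omega$ gives
$$\sum_x\mathbb P\Big(\sup_{Q\ni x}S_Q(\omega)>\lambda\Big)\le\|F\|_1/\lambda.\tag{19}$$

By (12), we need only count points $x\notin\Omega_\lambda(F)$. If $Q$ contains such a point, then $F\le|Q|$ on $Q$. So $f_i$ vanishes on $Q$ unless $H_i<|Q|$. For these $Q$:

- $S_Q=0$ if $|Q|\le H_\alpha$;
- $S_Q$ has period $W_j$ if $|Q|\le H_{j+1}$;
- $S_Q/\lambda$ is a convex combination of $0$ and translates of the $\sigma_i$ with $i<\beta$.

Let $Q^j(x)$ be the dyadic interval of length $H_j$ containing $x$. If $x\notin\Omega_\lambda(F)$ and $\mathcal M_k(x)>4\lambda$, then one of the following holds with $\omega=x$.

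(i) $S_Q(\omega)>4\lambda$ for some $Q\ni x$ with $|Q|\ge H_\beta$.

(ii) For some $\alpha\le j<\beta$, we have $S_{Q^{j+1}(x)}(\omega)\le3\lambda$, while $S_Q(\omega)>4\lambda$ for some $Q\ni x$ with $H_j\le|Q|<H_{j+1}$.

(iii) $S_{Q^j(x)}(\omega)>3\lambda$ for some $\alpha<j\le\beta$.

*Case (i).* The condition depends on $x$ only through $Q^\beta(x)$, and has period $W_\beta\le H_\beta$ in $\omega$. By (2) and (19), it accounts for at most $2\|F\|_1/\lambda$ points.

*Case (ii).* Let $\mathcal E_j(x,\omega)$ be the indicator of the condition for a given $j$. It depends on $x$ only through $Q^j(x)$. If that interval contains a point outside $\Omega_\lambda(F)$, then $\mathcal E_j(x,\cdot)$ has period $W_j\le H_j$. By (2), this case accounts for at most
$$2\,\mathbb E\sum_x\sum_j\mathcal E_j(x,\omega)\tag{20}$$
points.

Fix $\omega$, and let $x$ be uniformly distributed on a dyadic interval of length $H_\beta$. As $n$ decreases from $h_\beta$ to $h_\alpha$, the sequence $S_{Q_n(x)}(\omega)$ is a nonnegative martingale. It has at least $\sum_j\mathcal E_j(x,\omega)$ upcrossings of $[3\lambda,4\lambda]$. By Doob's upcrossing inequality, the expected number of upcrossings is at most the mean of the martingale divided by $\lambda$. Summing over the intervals gives
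$$\sum_x\sum_j\mathcal E_j(x,\omega)\le\|G(\cdot,\omega)\|_1/\lambda.$$
Thus (20) is at most $2\|F\|_1/\lambda$.

*Case (iii).* Take $z=h_\beta$ and $L=C2^\beta$. Here $C$ is an absolute integer large enough that $B(z)\le L$, $z\le e^L$ and $\beta\le L$. Since $L^8\ll2^{8\beta}=h_\alpha^{1/2}$ and $i_0$ is large, we have $H_\alpha\ge\exp(L^8)$.

Consider the dyadic intervals $J$ of length $H_\alpha$ containing a point $x\notin\Omega_\lambda(F)$ that satisfies (iii) with $\omega=x$. Since $S_Q\le L\langle F\rangle_Q$, they all lie in $\Omega_{\lambda/L}(F)$. Their total length is therefore at most $L\|F\|_1/\lambda$.

On each such $J$, apply Lemma 8 to the functions $S_{Q^j(x)}/\lambda$, $\alpha<j\le\beta$. These do not depend on the choice of $x\in J$. Summing over $J$ and using (19), we find that this case accounts for at most
$$\frac{\|F\|_1}\lambda+\frac3L\cdot\frac{L\|F\|_1}\lambda=\frac{4\|F\|_1}{\lambda}$$
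points. ∎

### Step 4: summing the levels

By Proposition 9, the set $\bigcup_k\{\mathcal M_k>1\}$ is negligible. Outside it,
$$\sum_k\mathcal M_k\le1+\sum_k\big(\min(\mathcal M_k,1)-(k+2)^{-2}\big)_+.$$
The $k$-th term of the last sum has $\ell^1$ norm
$$\int_{(k+2)^{-2}}^1\#\{\mathcal M_k>\lambda\}\,d\lambda\ll\log(k+2)\,\|F_k\|_1.$$
Since $i_{k+2}\ge e^{i_k}$, we have $\log^*f\ge\lfloor k/2\rfloor$ on the support of $F_k$. Hence $\log(k+2)\ll\kappa(f)$ there. Markov's inequality gives
$$\#\Big\{\sum_k\mathcal M_k>2\Big\}\ll\sum_uf(u)\kappa(f(u)).$$
Together with (15), this proves (11), and so (1).

Finally, (4), (5) and (7) give $\|A^*_{y,b}f\|_\infty\le C_1\|f\|_\infty$. Apply (1) to $f1_{f>\lambda}$ at level $C_1\lambda$, and integrate against $r\lambda^{r-1}d\lambda$. We obtain
$$\|A^*_{y,b}f\|_r^r\ll(2C_1)^r\|f\|_r^r\cdot r\int_1^\infty s^{-r}\kappa(s)\,ds.$$
Moreover,
$$r\int_1^\infty s^{-r}\kappa(s)\,ds=r'\int_0^\infty e^{-v}\kappa(e^{v/(r-1)})\,dv\ll r'\kappa(r'),$$
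because $\kappa(e^{vr'})\ll\kappa(v)+\kappa(r')$. This proves Theorem 1. ∎

## 5. Proof of Theorem 3

For a function $F$ of period $d$, put
$$KF(x)=\frac1{\phi(d)}\sum_{\substack{a\bmod d\\(a,d)=1}}F(x-a).$$
This does not depend on the choice of period. If $F$ and $G$ have coprime periods, the Chinese remainder theorem gives $K(FG)=KF\cdot KG$.

The multiplier of $K$ at a reduced fraction $a/d$ is $\mu(d)/\phi(d)$. Hence, if $F$ is real and has a period whose prime factors all exceed an integer $L$, then
$$\mathbb E|KF-\mathbb EF|^2\le L^{-2}\,\mathbb EF^2.\tag{21}$$

**Definition.** Let $T\ge2$ and $U$ be integers. A *$(T,U)$-cover* is a function $f:\mathbb Z\to[0,U]$, of period at most $U$, that has a witness at every $x\in\mathbb Z$. A *witness at $x$* is a triple $(F,d,N)$ such that:

- $F\ge0$ has period $d$, and $d$ has no prime factor $\le T$;
- $N$ is an integer with $2^{Td}\le N\le U$;
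- $f\ge F$ on $[x-N,x]$, and $KF(x)\ge1$.

In particular $U\ge2^T$. The constant function $1$ is a $(T,2^T)$-cover. We shall construct covers of small mean.

**Lemma 10.** Given a $(T,U)$-cover $f$, there is a $(T,2U^4)$-cover $\tilde f$ with a prime period $P\in(U^4,2U^4]$ such that
$$\mathbb E\tilde f\le\mathbb Ef+1/U,\qquad K\tilde f\ge\mathbb Ef-1/U\quad\text{everywhere}.$$

*Proof.* Choose $P$ by Bertrand's postulate. Extend $f|_{[0,P)}$ with period $P$, and add the indicator of $[-U,U]+P\mathbb Z$. Call the result $\tilde f$.

Points of $[U,P)$ keep their witnesses. Points of $[0,U)$ have the witness $(1,1,2^T)$. Translation gives witnesses at all other points. The two inequalities follow from
$$\Big|\sum_{0\le u<P}f(u)-P\,\mathbb Ef\Big|\le U^2,\qquad K\tilde f(x)=\frac{P\,\mathbb E\tilde f-\tilde f(x)}{P-1}.\qquad∎$$

Let $C_0$ be a large absolute integer.

**Lemma 11.** Let $0<\varepsilon\le1$ and $T\ge C_0\varepsilon^{-3}$. Let $f_1$ be a $(T,U)$-cover of mean $m\in[\varepsilon-\varepsilon^2/20,\varepsilon]$. Then there is an integer $T'\in[T,\exp_3(U)]$ with the following property. If there is a $(T',U')$-cover $f_2$ of mean at most $\varepsilon$, then there is a $(T,(U')^6)$-cover of mean at most $m-\varepsilon^3/400$.

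*Proof.* Let $\tilde f_1$ be given by Lemma 10, with prime period $P_1$. Put $L=U^6$. Form $q$ by multiplying the consecutive primes after $L$, stopping as soon as
$$\delta:=L\phi(q)/q\le\varepsilon/20.$$
Then $\delta\ge\varepsilon/40$. By Mertens' theorem, the last prime $p$ used satisfies $\log p\ll\varepsilon^{-1}L\log L\ll L^2$. Since $q\le4^p$, the integer $T'=TP_1q$ is at most $\exp_3(U)$.

*Auxiliary sets.* Define the $q$-periodic objects
$$g=\phi(q)1_{[0,L)+q\mathbb Z},\qquad\mathcal A=\{a:(a,q)=1\},\qquad E=\mathcal A+[0,L),$$
$$Z=\{K1_E>1/2\},\qquad D=(E^c\cup Z)+[-2U^4,0].$$
We have $\mathbb Eg=\delta$ and $Kg(x)=\#\{l\in[0,L):x-l\in\mathcal A\}$. Thus $Kg\ge1$ on $E$. Also $\mathbb P(E)\le\delta\le1/20$, so (21) and Chebyshev's inequality give $\mathbb P(Z)\le L^{-2}$.

The set $E^c+[-2U^4,0]$ is disjoint from $E_0=\mathcal A+[0,L-2U^4)$. Two distinct translates $\mathcal A+l$ with $0\le l<L$ intersect in density $\prod_{p\mid q}(1-2/p)\le(\delta/L)^2$. So $\mathbb P(E_0)\ge\delta(1-2U^{-2})-\delta^2/2$. It follows that
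$$\mathbb P(D)\le1-\delta+\delta^2/2+1/U.\tag{22}$$

*The new cover.* Apply Lemma 10 to $f_2$ to obtain $\tilde f_2$, and set
$$f=(1-m/4)\,g\tilde f_2+1_D\tilde f_1.$$
Its period and its maximum are at most $(U')^6$, because $U'\ge2^{T'}$.

If $x\in E^c\cup Z$, then $[x-2U^4,x]\subset D$. The witness for $\tilde f_1$ at $x$ is then a witness for $f$.

If $x\in E\setminus Z$, take a witness $(F_2,d_2,N)$ for $\tilde f_2$ at $x$. Put
$$F=(1-m/4)\,gF_2+1_D\tilde f_1,\qquad d=d_2qP_1.$$
Then $f\ge F$ on $[x-N,x]$. The period $d$ has no prime factor $\le T$, and $2^{Td}=2^{T'd_2}\le N$. The numbers $d_2,q,P_1$ are pairwise coprime. Also $K1_D(x)\ge1-K1_E(x)\ge1/2$ and $K\tilde f_1\ge m/2$. Therefore
$$KF(x)=(1-m/4)\,Kg(x)\,KF_2(x)+K1_D(x)\,K\tilde f_1(x)\ge1.$$
So $f$ is a cover.

*Its mean.* Each product in the definition of $f$ has factors with coprime periods. By (22),
$$\begin{aligned}
\mathbb Ef&\le\Big(1-\frac m4\Big)\delta\Big(\varepsilon+\frac1U\Big)+\Big(1-\delta+\frac{\delta^2}2+\frac1U\Big)\Big(m+\frac1U\Big)\\
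&\le m+\delta\Big(\varepsilon-m-\frac{m\varepsilon}4+\frac{\delta m}2\Big)+\frac4U.
\end{aligned}$$
The last bracket is at most $\varepsilon^2(\frac1{20}-\frac{19}{80}+\frac1{40})=-\frac{13}{80}\varepsilon^2$. Since $\delta\ge\varepsilon/40$ and $U\ge C_0\varepsilon^{-3}$, we get $\mathbb Ef\le m-\varepsilon^3/400$. ∎

### Iteration

Let $\varepsilon_0=1$ and $\varepsilon_{k+1}=\varepsilon_k-\varepsilon_k^2/20$. Then $1/\varepsilon_{k+1}-1/\varepsilon_k=1/(20-\varepsilon_k)$, so
$$1+k/20\le1/\varepsilon_k\le k+1.$$
Put $t_k=101^kk!$. We claim that, for every integer $T\ge C_0(k+1)^3$, there is a $(T,U)$-cover of mean at most $\varepsilon_k$ with $U\le\exp_{t_k}(T)$.

For $k=0$, use the constant function $1$. To pass from $k$ to $k+1$, start with a cover given by the induction hypothesis. While its mean exceeds $\varepsilon_{k+1}$, apply Lemma 11 with $\varepsilon=\varepsilon_k$, taking $f_2$ from the induction hypothesis at $T'$.

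At most $\lceil20/\varepsilon_k\rceil\le20(k+1)$ applications are needed. Each replaces $U$ by a number at most $\exp_{t_k+4}(U)$. Since $t_k+20(k+1)(t_k+4)\le t_{k+1}$, the claim follows.

### Conclusion

For large $X$, take
$$k=\Big\lfloor\frac{\kappa(X)}{2\log\kappa(X)}\Big\rfloor,\qquad T=C_0(k+1)^3.$$
Then $T\ge\max(y,N_0)$ and $t_k\le(3+\log^*X)^{2/3}$. Thus $t_k+T<\log^*X$. The claim provides a cover $f$ of mean $O(1/k)$ with $U\le\exp_{t_k+T}(1)<X$.

The Siegel–Walfisz theorem implies that, for all large $N$, all $q\le\log_2N$ and all $a$ coprime to $q$,
$$\sum_{p<N,\ p\equiv a\ (\mathrm{mod}\ q)}\log p\ge\frac N{2\phi(q)}.$$
Let $(F,d,N)$ be a witness for $f$ at $x$. Then $N_0\le2^T\le N\le X$, $(d,y)=1$ and $yd\le Td\le\log_2N$. Taking $q=yd$ gives
$$\frac{\phi(y)}N\sum_{p<N,\ p\equiv b\ (\mathrm{mod}\ y)}(\log p)\,f(x-p)\ge\tfrac12KF(x)\ge\tfrac12.\qquad∎$$

## 6. Proof of Corollary 4

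(a) For the lower bound, restrict the function of Theorem 3 to a long interval. For the upper bound, normalize the level to be $1$. The intervals $[u,u+X]$ with $|f(u)|>X$ contain at most $2\|f\|_1$ points in total. Outside them, only $f1_{|f|\le X}$ contributes to the averages. Apply (1) to this function.

(b) Calderón's transference principle turns (1) into the same inequality for $\sup_NN^{-1}\sum_{n<N}\Lambda(n)|f(\tau^nx)|$. Splitting the primes into dyadic ranges, and using $\sum_{k\ge1,\,2^k\le N}2^k/k\ll\pi(N)$, shows that this maximal function dominates a constant multiple of $\sup_N\pi(N)^{-1}\sum_{p\le N}|f(\tau^px)|$.

Hence the maximal function of $f1_{|f|>t}$ tends to $0$ in measure as $t\to\infty$. The averages of the bounded function $f1_{|f|\le t}$ converge almost everywhere by [1, 15]. So the averages of $f$ converge almost everywhere.

(c) Use the ergodic rotation $\tau x=x-1$ on the profinite integers $\widehat{\mathbb Z}$, with Haar measure. Periodic functions on $\mathbb Z$ extend to $\widehat{\mathbb Z}$.

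Apply Theorem 3 with $y=1$. Choose $X_k\ge k$ so large that the corresponding function $f_k$ satisfies $\psi(X_k^2)\,\mathbb Ef_k\le k^{-3}$. Put $f=\sup_kkf_k$. Since $\sum_k\int kf_k<\infty$, the supremum is finite and attained almost everywhere. Therefore
$$\int f\psi(f)\le\sum_kk\,\psi(X_k^2)\,\mathbb Ef_k<\infty.$$
At every point and for every $k$, Theorem 3 and the bound $\pi(N)\log N\ll N$ give an average of $f$ that is $\gg k$. The averages are therefore unbounded, and they diverge almost everywhere. ∎

## References

1. J. Bourgain, *An approach to pointwise ergodic theorems*, Lecture Notes in Math. 1317 (1988), 204–223.
2. Z. Buczolich and R. D. Mauldin, *Divergent square averages*, Ann. of Math. 171 (2010).
3. C. Giannitsi, M. T. Lacey, H. Mousavi and Y. Rahimi, *Improving and maximal inequalities for primes in progressions*, arXiv:2112.07700.
4. B. Green and T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010), Appendix D.
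5. R. Han, B. Krause, M. T. Lacey and F. Yang, *Averages along the primes: improving and sparse bounds*, arXiv:1909.02883.
6. M. T. Lacey, H. Mousavi and Y. Rahimi, *Endpoint $\ell^r$ improving estimates for prime averages*, arXiv:2101.10401.
7. P. LaVictoire, *Universally $L^1$-bad arithmetic sequences*, arXiv:0905.3865.
8. J. Li, *Sharp Orlicz endpoints for spatial-temporal ergodic averaging*, arXiv:2608.03767.
9. K. Mallesham, *Primes in sumsets*, arXiv:1710.07768.
10. H. Mousavi, *On the distribution of prime squares and its applications*, arXiv:2611.00485.
11. O. Ramaré and I. Z. Ruzsa, *Additive properties of dense subsets of sifted sequences*, J. Théor. Nombres Bordeaux 13 (2001).
12. E. M. Stein and N. J. Weiss, *On the convergence of Poisson integrals*, Trans. Amer. Math. Soc. 140 (1969).
13. B. Trojan, *Endpoint estimates for the maximal function over prime numbers*, arXiv:1907.04753.
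14. R. Urban and J. Zienkiewicz, *Weak type (1,1) estimates for a class of discrete rough maximal functions*, Math. Res. Lett. 14 (2007).
15. M. Wierdl, *Pointwise ergodic theorem along the prime numbers*, Israel J. Math. 64 (1988).
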